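# Universality of the Spectral Radius for Products of Large Non-Hermitian Random Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the spectral radius of the product of $k$ independent $n\times n$ matrices with i.i.d. complex entries, where $k$ may depend on $n$. For Gaussian entries, Jiang and Qi found three limit laws, according to whether $k/n$ tends to $0$, to a positive constant, or to $\infty$. We prove that all three are universal: they hold for every entry distribution with $E\xi=E\xi^2=0$, $E|\xi|^2=1$ and a finite eighth moment, whenever $k=o(n^3)$. This range is optimal, since at $k\asymp n^3$ the fourth cumulant shifts the limit. For $k=1$ we obtain the Gumbel law of Cipolloni, Erdős and Xu under a weaker moment assumption. The proof uses the characteristic polynomial and needs no local law or Dyson Brownian motion.

## 1 Introduction

Rider (2003) showed that the spectral radius of a complex Ginibre matrix has Gumbel fluctuations. Jiang and Qi (2017) considered the product of $k=k_n$ independent Ginibre matrices and discovered a transition from the Gumbel law to the log-normal law as $k/n$ grows. Qi and Xie (2020) treated rectangular factors, and Ma and Meng (2026) obtained exact rates of convergence. All these works rest on the determinantal structure of the Gaussian model. In their Comment 4, Jiang and Qi raise the question of non-Gaussian entries.

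For a single matrix, Bordenave, Chafaï and García-Zelada (2022) found the first-order behavior of the spectral radius under a second moment. Cipolloni, Erdős and Xu (2023) proved the Gumbel law for complex entries with finite moments of all orders. Chafaï, García-Zelada and Xu (2025) proved universality of the spectral radius of a ratio of two matrices when four moments match the Gaussian ones.

Less is known for non-Gaussian products. Kopel, O'Rourke and Vu (2020) treat bulk statistics for fixed $k$ under four-moment matching. For growing $k$, Hanin and Nica (2020) study the norm of the product applied to a vector, and Hanin and Jiang (2025) study the global law of the singular values. Aoun (2019) proves a central limit theorem for the spectral radius when $n$ is fixed. We know of no earlier result on the limit law of the spectral radius for non-Gaussian entries with $k\ge2$ and $n\to\infty$.

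### 1.1 Product Ensemble with General Entries

Let $\xi$ be a complex random variable, not depending on $n$, with
$$E\xi=E\xi^2=0,\qquad E|\xi|^2=1,\qquad E|\xi|^8<\infty. \tag{1.1}$$
Put $\chi=E|\xi|^4-2$. Let $\mathbf X_1,\dots,\mathbf X_k$ be independent $n\times n$ matrices whose entries are i.i.d. copies of $\xi$. Let $\rho_n$ be the spectral radius of
$$\mathbf P=n^{-k/2}\,\mathbf X_1\cdots\mathbf X_k .$$
Write $\Phi$ for the standard normal distribution function and $\psi$ for the digamma function.

**Theorem 1.** *Assume (1.1), and let $k=k_n$ be any sequence of positive integers.*

*(a) If $k/n\to0$, put $\gamma=n/k$ and $\beta_n=\log\gamma-\log\log\gamma-\frac12\log(2\pi)$. Then for $y\in\mathbb R$,*
$$\mathbb P\big(2\sqrt{\gamma\log\gamma}\,\log\rho_n-\beta_n\le y\big)\to\exp(-e^{-y}).$$

*(b) If $k/n\to\alpha\in(0,\infty)$, then for $x>0$,*
$$\mathbb P(\rho_n\le x)\to\prod_{j=0}^\infty\Phi\Big(\big(j+\tfrac12\big)\alpha^{1/2}+2\alpha^{-1/2}\log x\Big).$$

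*(c) If $k/n\to\infty$ and $k=o(n^4)$, then*
$$\frac{2\log\rho_n-k\big(\psi(n)-\log n-\chi n^{-2}\big)}{\sqrt{k/n}}\ \text{ converges weakly to } N(0,1).$$

For Gaussian $\xi$, parts (a) and (b) are Proposition 2.1 and Theorem 3(b) of Jiang and Qi (2017), and we use them to identify the limits. The factor $2$ in (a) agrees with their Proposition 2.1. It is omitted from the constant $\alpha_n$ in Theorem 3(a) of their arXiv version.

### 1.2 The Range of Universality

Let $\rho_n^{G}$ be the spectral radius for Gaussian $\xi$, and put $D_n=\sup_x|\mathbb P(\rho_n\le x)-\mathbb P(\rho_n^G\le x)|$.

**Theorem 2.** *Assume (1.1). If $k=o(n^3)$, then $D_n\to0$. If $k/n^3\to s\in(0,\infty)$, then $D_n\to2\Phi(|\chi|\sqrt s/2)-1$.*

Thus $o(n^3)$ cannot be enlarged when $\chi\ne0$. An example is the uniform distribution on $\{\pm1,\pm i\}$, which has $\chi=-1$.

**Strategy of the proofs.** Following Bordenave, Chafaï and García-Zelada (2022), we work with $f(z)=\det(\mathbf I-z\mathbf P)$. The main tool is a second moment bound for polynomials in the entries, with the sharp constant in the exponent (Lemma 2.3).

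For (a), we multiply $f$ by a zero-free polynomial which removes its low-frequency fluctuations. The minimum modulus of the result over a disc can then be compared with the Gaussian case by Lindeberg's method. We smooth the minimum as in Chatterjee (2005) and Chernozhukov, Chetverikov and Kato (2013). This handles the whole circle at once, so no decorrelation estimate is needed.

For (b), a symmetry of the factors already replaced cancels the third-order terms in Lindeberg's method. For (c), we reduce the problem to the growth of one vector and refine the martingale argument of Hanin and Nica (2020).

**Comments.**

1. No density, symmetry or further moment matching is assumed. We do not claim that the exponent $8$ in (1.1) is optimal.
2. The condition $E\xi^2=0$ is used throughout, so real entries are not covered.
3. For $k=1$, Cipolloni, Erdős and Xu (2023) also obtain Poisson statistics for the extreme eigenvalues. We consider only the spectral radius.

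Section 2.1 contains the moment bounds. The three parts of Theorem 1 are proved in Sections 2.2–2.4, and Theorem 2 in Section 2.5.

## 2 Proofs

Throughout, $\gamma=n/k$, $f(z)=\det(\mathbf I-z\mathbf P)=\sum_m f_mz^m$ and $p_j=\operatorname{tr}\mathbf P^j$. Constants $C,c>0$ may depend on the law of $\xi$ and on quantities declared fixed. "W.h.p." means with probability tending to one.

### 2.1 Moment Inequalities

Consider the directed graph with vertices $(j,i)$, where $j\in\mathbb Z/k\mathbb Z$ is the *level* and $1\le i\le n$. The entry $(\mathbf X_j)_{ii'}$ is written $x_e$, where $e$ is the edge from $(j-1,i)$ to $(j,i')$. This edge lies in *layer* $j$. Loops occur only when $k=1$.

We identify a monomial $x^\nu=\prod_e x_e^{\nu_e}$ with the multigraph $\nu$ and put $\operatorname{rep}(\nu)=\sum_e(\nu_e-1)_+$. The *divergence* of $\nu$ at a vertex is its out-degree minus its in-degree. If the divergence vanishes everywhere, $d_v$ denotes the out-degree at $v$. Such a $\nu$ is called *$H$-sparse* if
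$$\sum_{w:\ \nu_{(v,w)}>0}(1+d_w)\le H\quad\text{for every vertex } v .$$
This implies $\nu_e\le H$ for all $e$. A divergence-free multigraph with $m$ edges per layer is $2m$-sparse.

By the Cauchy–Binet formula, $n^{km/2}f_m$ is a signed sum of $(n(n-1)\cdots(n-m+1))^k$ distinct monomials, each with all $d_v\le1$. For independent centered entries of variance one these monomials are orthonormal. Hence
$$E|f_m|^2=\prod_{i<m}(1-i/n)^k\le\exp\{-m(m-1)/(2\gamma)\}. \tag{2.1}$$

We use standard notation for symmetric functions (Macdonald, 1995). For a partition $\mu$ with $\ell(\mu)$ parts, $p_\mu=\prod_ip_{\mu_i}$, and $z_\mu$ is the order of the centralizer of a permutation of cycle type $\mu$. For a formal expression $Q=\sum c_\mu p_\mu$ and $\kappa\ge1$, put
$$Q^+=\sum|c_\mu|p_\mu,\qquad \|Q\|_\kappa^2=\sum|c_\mu|^2z_\mu\kappa^{\ell(\mu)} .$$
Equivalently, $\|Q\|_\kappa$ is the $L^2$ norm of $Q$ after the substitution $p_j=\sqrt{\kappa j}\,Z_j$, where the $Z_j$ are independent standard complex Gaussians.

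A polynomial in the entries is *dominated* by another if its coefficients are at most the corresponding ones in absolute value. Thus $Q$ is dominated by $Q^+$, and domination is preserved by products.

Fix a large constant $K$ and let $b\ge4$. Independent entries $x_e$ are called *$b$-admissible* if $Ex_e=Ex_e^2=0$, $E|x_e|^2=1$ and
$$E|x_e|^j\le Kb^{(j-4)/2}\qquad\text{for integers }4\le j\le b. \tag{2.2}$$
Then also $E|x_e|^j\le Kb^{(j-3)/2}$ for $3\le j\le b$. Standard complex Gaussians are $b$-admissible. The next lemma makes our entries $b$-admissible for every $b\ge(kn^2)^{1/4}$, while leaving $\mathbf P$ unchanged w.h.p.

**Lemma 2.1.** *There is a variable $\tilde\xi$, coupled with $\xi$, such that $E\tilde\xi=E\tilde\xi^2=0$, $E|\tilde\xi|^2=1$, $E|\tilde\xi|^4\le K$, $|\tilde\xi|\le(kn^2)^{1/8}$ and $\mathbb P(\tilde\xi\ne\xi)=o(1/(kn^2))$.*

**Proof.** Put $s=(kn^2)^{1/8}/4$ and $q=s^{-2}E[|\xi|^2;|\xi|>s]$. Then $\mathbb P(|\xi|>s)\le q=o(s^{-8})$, and we may assume $q>0$. Let $A$ be the union of $\{|\xi|>s\}$ and an independent event of probability $q$. Then $q\le\mathbb P(A)\le2q$ and $E[|\xi|^2\mid A]\le s^2+1\le2s^2$.

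Let $\mathbf m$ and $\Sigma$ be the conditional mean and covariance of $\xi\in\mathbb R^2$ given $A$. Set $\tilde\xi=\xi$ off $A$ and $\tilde\xi=\mathbf m+\Sigma^{1/2}\varepsilon$ on $A$, with $\varepsilon$ independent and uniform on $\{\pm1\}^2$. The mean and covariance are preserved, $|\tilde\xi|\le4s$, and $E|\tilde\xi|^4\le E|\xi|^4+2q(4s)^4$. ∎

From now on $B=144K^2b$.

**Lemma 2.2.** *Let $b\ge\sqrt n$ and let the entries be $b$-admissible. Let $R=\sum R_\nu x^\nu$ have total degree at most $N$ and degree at most $b/2$ in each variable. If all its monomials have the same divergence, then*
$$E|R|^2\le3\exp(N/b)\sum_\nu|R_\nu|^2B^{\operatorname{rep}(\nu)} .$$

**Proof.** Put $\omega_{e,a}=Ex_e^a$, $\varphi_{e,0}=1$ and $\varphi_{e,a}=x_e^a-\omega_{e,a}$ for $a\ge1$. By the Cauchy–Schwarz inequality and (2.2),
$$E\Big|\sum_aq_a\varphi_{e,a}\Big|^2\le|q_0|^2+\Big(1+\frac1b\Big)|q_1|^2+(1+b)\sum_{a\ge2}2^{a-1}Kb^{a-2}|q_a|^2 .$$
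The coefficient of $|q_a|^2$ is at most $(4Kb)^{a-1}$ for $a\ge2$. Inequalities between nonnegative quadratic forms pass to tensor products. So, writing $R=\sum_{\nu'}\tilde R_{\nu'}\prod_e\varphi_{e,\nu'_e}$, we get
$$E|R|^2\le\exp(N/b)\sum_{\nu'}|\tilde R_{\nu'}|^2(4Kb)^{\operatorname{rep}(\nu')}. \tag{2.3}$$
Since $\omega_{e,1}=\omega_{e,2}=0$,
$$\tilde R_{\nu'}=\sum_{\nu''}R_{\nu'+\nu''}\prod_e\omega_{e,\nu''_e},$$
where $\nu''$ is edge-disjoint from $\nu'$ and all its nonzero multiplicities are at least $3$. For given $\nu'$, the divergence of $\nu''$ is prescribed.

We claim that the supports $S$ of multigraphs with a prescribed divergence satisfy
$$\sum_S(18n)^{-|S|}\le3. \tag{2.4}$$
Let $U$ be the set of vertices of positive divergence, so that $|U|\le|S|$. An edge of $S$ whose tail is not in $U$ is preceded by some edge of $S$, and we choose one as its parent. This decomposes $S$ into trees growing from $U$ and directed cycles with trees growing from the heads of their edges.

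Give each edge the weight $1/(6n)$. The total weight $t_h$ of trees of height at most $h$ at a given vertex satisfies $t_0=1$ and $t_{h+1}\le(1+t_h/(6n))^n$. So $t_h\le3$. There are at most $n^l$ cycles of length $l$, so all collections of cycles, with their trees, weigh at most $\exp(\sum_{l\ge1}2^{-l})\le3$. Hence $\sum_S(6n)^{-|S|}\le3^{|U|+1}$, and (2.4) follows.

Apply the Cauchy–Schwarz inequality to $\tilde R_{\nu'}$ with weights $\prod_{e:\nu''_e>0}2^{-\nu''_e}(18n)^{-1}$, whose sum is at most $3$ by (2.4). Since $n\le b^2$, we have $18n2^a|\omega_{e,a}|^2\le(72K^2b)^{a-1}$ for $a\ge3$. Therefore
$$|\tilde R_{\nu'}|^2\le3\sum_{\nu''}|R_{\nu'+\nu''}|^2(72K^2b)^{\operatorname{rep}(\nu'')} .$$
Insert this in (2.3). Each $\nu$ has at most $2^{\operatorname{rep}(\nu)}$ decompositions $\nu'+\nu''$, which gives the result. ∎

**Lemma 2.3.** *Let $b\ge\sqrt n$, let the entries be $b$-admissible, and suppose $\theta:=BH/n\le1/4$. Let $Q=\sum_{|\mu|=m}c_\mu p_\mu$ with $c_\mu\ge0$. Let $e$ be an edge and $a\ge0$ an integer. Let $R$ be a polynomial in the entries, not involving $x_e$ if $a\ge1$. Suppose that $x_e^aR$ is dominated by $Q$ and that its monomials are $H$-sparse. Then, with $0^0=1$,*
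$$E|R|^2\le3\,(a\delta_e^2)^a\exp\Big\{\Big(\frac12+3\theta\Big)\frac{m^2}\gamma+\frac{km}b\Big\}\|Q\|_\kappa^2,$$
*where*
$$\kappa=2+\frac{6Bm}n,\qquad \delta_e^2=\frac{4(\kappa m+4B/k)}{n^2}+\frac2n\,I(e\text{ is a loop}).$$

**Proof.** Note that $H\le b/4$, so Lemma 2.2 applies to $R$.

*Step 1: Reduction to Pólya urns.* Given $\mu$, arrange $km$ *positions* in cycles of lengths $k\mu_1,k\mu_2,\dots$, with consecutive positions at consecutive levels. A *slot* is the step from a position to its successor. A *labeling* $y$ assigns to each position a vertex of its level. It assigns an edge to each slot, and so defines a multigraph $\nu(y)$. We have $p_\mu=n^{-km/2}\sum_yx^{\nu(y)}$.

Let $N_\mu(\nu)$ count the labelings with $\nu(y)=\nu$. We have $\sum_\mu p_\mu/z_\mu=1/\det(\mathbf I-\mathbf P)$ as formal series. MacMahon's master theorem, applied to the weighted adjacency matrix of our graph, therefore gives
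$$\sum_{|\mu|=m}\frac{N_\mu(\nu)}{z_\mu}=\frac{\prod_vd_v!}{\prod_{e'}\nu_{e'}!}$$
for divergence-free $\nu$ with $m$ edges per layer. By the Cauchy–Schwarz inequality, the coefficients of $Q$ satisfy
$$Q_\nu^2\le n^{-km}\,\frac{\prod_vd_v!}{\prod_{e'}\nu_{e'}!}\sum_\mu c_\mu^2z_\mu N_\mu(\nu).$$

Let $E_\mu$ denote expectation for the probability measure on labelings proportional to $\prod_vd_v!$. Its normalization is
$$n^{-km}\sum_y\prod_vd_v!=\prod_{i<m}(1+i/n)^k\le\exp\{m^2/(2\gamma)\}.$$
Under this measure the levels are independent Pólya urns, so the labels at each level are exchangeable. In particular, suppose some labels have been revealed and $w$ occurs $d'_w$ times among them. Then a further position has label $w$ with conditional probability at most $(1+d'_w)/n$.

If $a\ge1$, call the slots carrying $e$, and their end positions, *pinned*. If $a=0$, nothing is pinned. Order the other slots in any deterministic way depending on the pinned set, and call one *repeated* if its edge occurs at an earlier unpinned slot. The number $\mathcal N$ of repeated slots does not depend on the order. Put
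$$J_\mu=E_\mu\big[B^{\mathcal N};\ \text{exactly $a$ slots are pinned, and }\nu(y)\text{ is $H$-sparse}\big].$$
By Lemma 2.2, it suffices to prove
$$J_\mu\le a!\,(a\delta_e^2)^a\exp(3\theta m^2/\gamma)\,\kappa^{\ell(\mu)}. \tag{2.5}$$

*Step 2: The pinned positions.* Fix the set of pinned slots. Removing them leaves $a$ *open strands*, each with $r\ge0$ slots and two pinned ends. The cycles with no pinned slot are called *closed strands*. An open strand with $r=0$ is possible only if $e$ is a loop.

Reveal the pinned positions first. If $e$ is not a loop, they have the required labels with probability at most $(a!)^2n^{-2a}$. If $e$ is a loop, the bound is $l!\,n^{-l}$, where $l-a$ is the number of open strands with $r\ge1$. In both cases the probability is at most $a!$ times one factor per open strand:

- $2a/n^2$ if $r\ge1$;
- $I(e\text{ is a loop})/n$ if $r=0$.

*Step 3: The repeated slots.* Go through the strands one after another in the forward direction, opening each closed strand at a fixed position. This orders the unpinned slots. Fix the set of repeated slots, and split it into maximal runs of consecutive slots within strands. As the labels are revealed, two kinds of constraint appear.

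- The first position of a run, unless it is pinned, must have a label already seen. This has conditional probability at most $2m/n$.
- The head of a repeated slot, unless that slot ends its strand, must be the head of an earlier edge with the same tail. This has conditional probability at most $\sum_w(1+d'_w)/n$, summed over such heads $w$. If the sum exceeds $H/n$, then $\nu(y)$ cannot be $H$-sparse, so we may use the bound $H/n$.

These constraints concern distinct positions. Including its weight $B^j$, a run of length $j$ therefore contributes at most the following.

| Starts at a pinned position | Ends its strand | Contribution |
|---|---|---|
| no | no | $(2m/n)\theta^j$ |
| no | yes | $(2m/n)B\theta^{j-1}$ |
| yes | no | $\theta^j$ |
| yes | yes | $B\theta^{j-1}$ |

Now sum over the sets of repeated slots. Runs of the first type give at most $(1+3\theta m/n)^{km}\le\exp(3\theta m^2/\gamma)$ in total. The other types give at most $1+3Bm/n=\kappa/2$ for each closed strand, and at most $\kappa+B\theta^{r-1}$ for each open strand of length $r\ge1$. Together with Step 2, an open strand of length $r$ contributes at most
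$$h(r)=\frac{2a}{n^2}\big(\kappa+B\theta^{(r-1)_+}\big)+\frac1n\,I(e\text{ is a loop},\ r=0).$$
This function is non-increasing in $r$.

*Step 4: The sum over pinned sets.* On each cycle, mark one position at the level of the head of $e$. Going round from the mark, locate each pinned slot by the number $d$ of slots separating it from the previous pinned slot, or from the mark if it is the first. Then $0\le d<km$ and $d\equiv-1 \pmod k$. Also $d$ is at most the length of the strand ending at that slot.

Since $\theta\le1/4$, summing over these $m$ values of $d$ gives $\sum_d\theta^{(d-1)_+}\le4/k$. Hence $\sum_dh(d)\le a\delta_e^2/2$ for $a\ge1$. The $a$ pinned slots can be distributed among the cycles in at most $2^{a+\ell(\mu)}$ ways. This proves (2.5). ∎

We also need an exact Gaussian formula. For $k=1$ it is a standard tool; see Fyodorov and Khoruzhenko (2007).

**Lemma 2.4.** *Let $Q=\sum a_\lambda s_\lambda$ be expanded in Schur functions, so that $\|Q\|_1^2=\sum|a_\lambda|^2$. For Gaussian entries,*
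$$E|Q|^2=\sum_\lambda|a_\lambda|^2w_\lambda,\qquad w_\lambda=\prod_{(i,j)\in\lambda}\Big(1+\frac{j-i}n\Big)^k\le\exp\Big\{\frac1\gamma\sum_{(i,j)\in\lambda}(j-i)\Big\}.$$

**Proof.** The eigenvalues of $\mathbf P$ have density proportional to $\prod_{i<j}|z_i-z_j|^2\prod_iw(|z_i|)$, where $\int|z|^{2j}w(|z|)\,d^2z$ is proportional to $(j!/n^j)^k$ (Akemann and Burda, 2012). Write $s_\lambda$ as a ratio of determinants and apply Andréief's identity. Distinct Schur functions are orthogonal, and
$$E|s_\lambda|^2=n^{-k|\lambda|}\prod_{i=1}^n\Big(\frac{(\lambda_i+n-i)!}{(n-i)!}\Big)^k=w_\lambda .$$
If $\lambda$ has more than $n$ rows, both $s_\lambda(\mathbf P)$ and $w_\lambda$ vanish. ∎

### 2.2 The Proof of Theorem 1(a)

Here $\gamma\to\infty$. Put $L=\log\gamma$ and
$$b=\sqrt{nk},\quad m_0=\lfloor\sqrt\gamma/L^4\rfloor,\quad m_1=\lfloor\sqrt\gamma/L^2\rfloor,\quad M=\lfloor\tfrac12\sqrt{\gamma L}\rfloor,\quad H=44m_1,$$
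$$r_*=\exp\big\{-(\tfrac12-L^{-1/8})\sqrt{L/\gamma}\big\}.$$
Model $0$ has Gaussian entries and model $1$ has the entries $\tilde\xi$ of Lemma 2.1. We write $\mathbb P_i$ and $E_i$ accordingly. In a *mixed model*, each entry has one of these two laws. All mixed models are $b$-admissible, and our estimates are uniform over them.

We have $\theta=O(L^{-2})$. For $m\le4M$, Lemma 2.3 becomes
$$E|R|^2\le\gamma^{o(1)}(a\delta_e^2)^a\exp\{m^2/(2\gamma)\}\,\|Q\|_{\kappa_*}^2, \tag{2.6}$$
where now $\kappa_*=C\sqrt L$ and $\delta_e^2=CL\sqrt\gamma/n^2+2I(e\text{ is a loop})/n$. Observe that
$$bH\max_e\delta_e^2\to0,\qquad\sum_e\delta_e^3\le\gamma^{-1/4+o(1)}. \tag{2.7}$$
For $m\le m_1$, Lemma 2.3 holds with $\kappa=2+o(1)$ and a bounded exponential factor. We will repeatedly use that a polynomial $q(z)=\sum_{m\le N}q_mz^m$ satisfies
$$\sup_{|z|\le r}|q(z)|^2\le(N+1)\sum_m|q_m|^2r^{2m}. \tag{2.8}$$

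Define $S(z)=\sum_{j\le m_0}p_jz^j/j$, and let $u(z)$ be the Taylor polynomial of degree $m_1$ of $\exp S(z)$. Put
$$F=fu=\sum_mF_mz^m,\qquad G=\sum_{m\le M}F_mz^m,\qquad g=f\exp S .$$
As a formal series, $g=\exp(-\sum_{j>m_0}p_jz^j/j)$.

A product of at most four monomials of $F$ is $H$-sparse. Indeed, its degrees satisfy $d_v\le4+d_v''$, where the $d''_v$ sum to at most $4m_1$ on each level. So a vertex has at most $8m_1$ out-neighbors, and the sum defining sparsity is at most $40m_1+4m_1$.

Next let $\mathcal A=\sum_{m\le3M}F_m^+$. We claim that for integers $p\ge1$ and $\kappa\ge1$ with $p\kappa=O(\sqrt L)$,
$$\|\mathcal A^p\|_\kappa^2\le\exp(Cp^2\kappa\log L). \tag{2.9}$$
Write $F=g-f(\exp S-u)$. In the basis $p_\mu$, the coefficients of $\exp S-u$ are at most those of $\exp(-m_1/m_0+3S)$. So the coefficients of $\mathcal A$ are at most those of
$$\exp(Y_1)+\exp(-L^2/2+4Y_2),\qquad Y_1=\sum_{m_0<j\le3M}\frac{p_j}j,\quad Y_2=\sum_{j\le3M}\frac{p_j}j .$$
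After the substitution $p_j=\sqrt{\kappa j}Z_j$, the variables $Y_1$ and $Y_2$ are complex Gaussians with variances at most $C\kappa\log L$ and $\kappa L$. For such a variable, $E|\exp Y|^{2p}=\exp(p^2E|Y|^2)$. The triangle inequality in $L^{2p}$ gives (2.9).

Terms of different degrees are orthogonal for $\|\cdot\|_\kappa$. So (2.9) also bounds the sum of the squared norms of the homogeneous parts of $\mathcal A^p$.

**Lemma 2.5.** *In both models, w.h.p. $|u\exp(-S)-1|\le1/2$ on $|z|\le1$.*

**Proof.** Let $p=\lfloor L\rfloor$ and $r=\exp(1/m_0)$. The polynomial $S^p$ has degree at most $m_1$, and $\|S(r)^p\|_3^2\le p!\,(CL)^p$. By Lemma 2.3 and (2.8),
$$E\sup_{|z|\le r}|S|^{2p}\le C\gamma(CL^2)^p .$$
So w.h.p. $|S|\le L^{3/2}$ on $|z|\le r$. By Cauchy's estimate, on $|z|\le1$,
$$|\exp S-u|\le m_0\exp(L^{3/2}-m_1/m_0)=o(\exp(-L^{3/2})).\qquad∎$$

Write $\|q\|=\sup_{|z|\le r_*}|q(z)|$. For $m=t\sqrt{\gamma L}$ with $t\le2$, we have $r_*^{2m}=\gamma^{-t+o(1)}$ and $\exp\{m^2/(2\gamma)\}=\gamma^{t^2/2}$.

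**Lemma 2.6.** *In both models, w.h.p. $\|F-G\|\le\gamma^{-1/20}$.*

**Proof.** First let $M<m\le3M$, so that $1/2\le t\le3/2$. Up to sign, $f_j$ is the $j$th elementary symmetric function. By Pieri's rule, every $s_\lambda$ in $F_m=\sum_{j\le m_1}u_jf_{m-j}$ has at least $m-m_1$ rows. For such $\lambda$,
$$\sum_{(i,j)\in\lambda}(j-i)\le-\tfrac12(m-m_1-1)^2+m_1^2 .$$
Since $mm_1=o(\gamma)$, Lemma 2.4 gives $E_0|F_m|^2\le C\gamma^{-t^2/2}\|F_m^+\|_1^2$.

To pass to model 1, replace the entries one at a time. Write $F_m=\sum_{a\le H}x_e^aF_{m,a}$ with $F_{m,a}$ free of $x_e$. By (2.6),
$$E|F_{m,a}|^2\le A_m^2(a\delta_e^2)^a,\qquad A_m^2=\gamma^{t^2/2+o(1)}\|F_m^+\|_{\kappa_*}^2 .$$
The moments $Ex_e^a\bar x_e^{a'}$ of the two laws agree when $a+a'\le2$. So replacing $x_e$ changes $E|F_m|^2$ by at most
$$CA_m^2\sum_{j=3}^{2H}(j+1)\,b^{(j-3)/2}(j\delta_e^2)^{j/2}\le CA_m^2\delta_e^3,$$
by (2.7). Summing over $e$, we get in both models
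$$E|F_m|^2r_*^{2m}\le\gamma^{o(1)}\big(\gamma^{-t^2/2-t}+\gamma^{t^2/2-t-1/4}\big)\|F_m^+\|_{\kappa_*}^2\le\gamma^{-5/8+o(1)}\|F_m^+\|_{\kappa_*}^2 .$$
By (2.8) and (2.9),
$$E\Big\|\sum_{M<m\le3M}F_mz^m\Big\|^2\le\gamma^{-1/8+o(1)} .$$

The terms with $m>3M$ have total norm at most
$$\Big(\sum_j|u_j|\Big)\Big(\sum_{j>3M-m_1}|f_j|r_*^j\Big).$$
By Lemma 2.3, $\sum_jE|u_j|^2\le C\exp\{(2+o(1))\sum_{j\le m_0}1/j\}\le\gamma^{1+o(1)}$. So the first factor has $L^2$ norm at most $\gamma^{3/4+o(1)}$. By (2.1), the second has $L^2$ norm at most
$$(1-r_*)^{-1}\gamma^{-9/16-3/4+o(1)}\le\gamma^{-13/16+o(1)} .$$
Hence $E\|F-G\|\le\gamma^{-1/16+o(1)}$, and Markov's inequality finishes the proof. ∎

**Proposition 2.1.** *Put $\tau=\gamma^{-1/100}$. For $r\le r_*$, let $Y$ be either $\max_{|z|\le r}|F|$ or $\min_{|z|\le r}|F|$. Then for $i,j\in\{0,1\}$, uniformly in $r$ and $s$,*
$$\mathbb P_i(Y\le s)\le\mathbb P_j(Y\le s+\tau)+o(1).$$

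**Proof.** *Step 1: Dependence on one entry.* In a mixed model, write $G=\sum_{a\le H}x_e^aG_a$ with $G_a$ free of $x_e$. The coefficient of $z^m$ in $x_e^{4a}G_a^4$ is dominated by the degree-$m$ part of $\mathcal A^4$, and its monomials are $H$-sparse. Here $m\le4M$, so $t\le2$ and $t^2/2-t\le0$. By (2.6), (2.8) and (2.9),
$$\big(E\|G_a\|^8\big)^{1/8}\le A\,(4a\delta_e^2)^{a/2},\qquad A=\gamma^{1/16+o(1)}. \tag{2.10}$$
In the same way $E\|G\|^8\le A^8$.

Put $h=G-G_0$, and let $E_e$ denote expectation over $x_e$ alone. Sum (2.10) over $a$, using (2.2), (2.7) and $Ex_e=Ex_e^2=0$. This gives
$$E\|h\|^3\le C(A\delta_e)^3,\qquad E\|h-x_eG_1\|^2\le C(A\delta_e^2)^2,\qquad E\|E_eh\|\le CA\delta_e^3. \tag{2.11}$$

*Step 2: Smoothing.* Choose a $\gamma^{-3}$-net $z_1,\dots,z_N$ of the disc $|z|\le r$, with $N=O(\gamma^6)$. Put $\varepsilon=\tau/10$ and $\beta=CL/\varepsilon$. Define
$$\sigma(G)=\pm\beta^{-1}\log\sum_{l=1}^N\exp\Big\{\pm\beta\big(|G(z_l)|^2+\varepsilon^2\big)^{1/2}\Big\},$$
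with the upper signs for the maximum and the lower signs for the minimum.

W.h.p. $\|G\|\le\gamma$, and then $\|G'\|\le\gamma^2$ by Bernstein's inequality. With Lemma 2.6, this shows that $|\sigma(G)-Y|\le3\varepsilon$ w.h.p. in both models.

Let $\Psi$ be $\sigma$ composed with a smooth step function which equals $1$ below $s+3\varepsilon$ and $0$ above $s+7\varepsilon$. Direct differentiation shows that, for $l=1,2,3$, the $l$th real derivative of $\Psi$ is bounded by $C\beta^l$ with respect to the norm $\|\cdot\|$. It remains to prove $E_0\Psi(G)-E_1\Psi(G)\to0$.

*Step 3: Replacement.* By Taylor's formula and (2.11),
$$E\Psi(G)=E\Psi(G_0)+\tfrac12E\,D^2\Psi(G_0)[x_eG_1,x_eG_1]+O\big((\beta A\delta_e)^3\big).$$
The first two terms are the same for both laws of $x_e$. Replacing all entries in turn and using (2.7), we obtain
$$|E_0\Psi(G)-E_1\Psi(G)|\le\gamma^{\frac3{100}+\frac3{16}-\frac14+o(1)}\to0.\qquad∎$$

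Put $\mathcal E=\exp(L^{3/4}/3)$ and $r_0=\exp(-\sqrt{L/\gamma})$.

**Lemma 2.7.** *In both models, w.h.p. $|F|\le2\mathcal E$ on $|z|\le r_*$ and $|F|\ge1/(8\mathcal E)$ on $|z|\le r_0^2$.*

**Proof.** Consider first model 0, and let $p=\lfloor L^{1/4}\rfloor$. By Pieri's rule, the Schur functions in the coefficients of $G^p$ have $\lambda_1\le p(m_1+1)$ and $|\lambda|\le pM$. Thus $w_\lambda\le\exp(|\lambda|\lambda_1/\gamma)\le C$. By Lemma 2.4, (2.8) and (2.9),
$$E_0\|G\|^{2p}\le\gamma^{1/2+o(1)} .$$
Since $(\mathcal E/4)^{2p}=\gamma^{2/3+o(1)}$, w.h.p. $\|G\|\le\mathcal E/4$. Lemmas 2.6 and 2.5 then give $\|F\|\le\mathcal E/2$ and $\|g\|\le\mathcal E$.

Let $v$ be the Taylor polynomial of $1/g$ of degree $m_2=\lceil L^{1/4}\sqrt\gamma\rceil$. The coefficients of $v(1)$ in the basis $p_\mu$ are at most those of $\exp(Y_1)$, so $\|v(1)^p\|_1^2=\gamma^{o(1)}$. The degree of $v^p$ is at most $2\sqrt{\gamma L}$, and for $|\lambda|$ in this range
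$$w_\lambda r_0^{2|\lambda|}\le\exp\{|\lambda|^2/(2\gamma)\}\,r_0^{2|\lambda|}\le1 .$$
As before, it follows that w.h.p. $|v|\le\mathcal E$ on $|z|\le r_0$.

The function $gv-1$ vanishes at $0$ to order greater than $m_2$, and $r_0^{m_2}\le\mathcal E^{-3}$. By the Schwarz lemma,
$$|gv-1|\le(\mathcal E^2+1)\mathcal E^{-3}\le1/2\qquad\text{on }|z|\le r_0^2 .$$
So on this disc $|g|\ge1/(2\mathcal E)$ and $|F|\ge1/(4\mathcal E)$. Since $\tau=o(1/\mathcal E)$, Proposition 2.1 carries both bounds over to model 1. ∎

**Lemma 2.8.** *Let $\varphi$ be analytic near the closed unit disc, with $|\varphi|\le1$ on the disc and $\varphi(0)\ne0$. Suppose $|w|=1-\varepsilon$ with $\varepsilon>0$, and all zeros of $\varphi$ in the disc are at distance at least $d\in(0,1]$ from $w$. Then*
$$\log\frac1{|\varphi(w)|}\le\frac C\varepsilon\,\log\frac2d\,\log\frac1{|\varphi(0)|}.$$

**Proof.** Write $\varphi$ as a finite Blaschke product times a zero-free function bounded by $1$. Harnack's inequality handles the second factor. A zero $\zeta$ contributes $\log(1/|\zeta|)\ge1-|\zeta|$ at $0$, and at $w$ it contributes
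$$\frac12\log\Big(1+\frac{(1-|w|^2)(1-|\zeta|^2)}{|w-\zeta|^2}\Big).$$
If $|w-\zeta|\ge\varepsilon/2$, this is at most $8(1-|\zeta|)/\varepsilon$. Otherwise $1-|\zeta|\ge\varepsilon/2$, and it is at most $\log(2/d)$. ∎

**Proof of Theorem 1(a).** Put $r(y)=\exp\{-(\beta_n+y)/(2\sqrt{\gamma L})\}$, and fix $y<y'$. Then
$$r_*-r_0^2\asymp\sqrt{L/\gamma},\qquad r_*-r(y)\asymp L^{-1/8}\sqrt{L/\gamma},\qquad r(y)-r(y')\asymp L^{-1}\sqrt{L/\gamma}.$$
Suppose that $\rho_n\le1/r(y)$ and that the events of Lemmas 2.5 and 2.7 occur. Then $F$ has no zero in $|z|<r(y)$.

For $r_0^2<|z|\le r(y')$, apply Lemma 2.8 to $F/(2\mathcal E)$ on the disc with center $r_0^2z/|z|$ and radius $r_*-r_0^2$. We may take $\varepsilon\ge cL^{-1/8}$ and $d\ge c/L$, so
$$\log\big(2\mathcal E/|F(z)|\big)\le CL^{7/8}\log L=o(L).$$
Hence $Y=\min_{|z|\le r(y')}|F|$ exceeds $2\tau$ for large $n$. Conversely, $Y>0$ implies $\rho_n<1/r(y')$. By Proposition 2.1, for $i,j\in\{0,1\}$,
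$$\mathbb P_i\big(\rho_n\le1/r(y)\big)\le\mathbb P_i(Y>2\tau)+o(1)\le\mathbb P_j(Y>\tau)+o(1)\le\mathbb P_j\big(\rho_n\le1/r(y')\big)+o(1).$$
The Gaussian limit $\exp(-e^{-y})$ is continuous, so model 1 has the same limit. Lemma 2.1 completes the proof. ∎

### 2.3 The Proof of Theorem 1(b)

We again use the entries $\tilde\xi$. Fix $m$, put $\mathbf f=(f_1,\dots,f_m)$, and fix $\Psi\in C_c^\infty(\mathbb C^m)$. We show that $E\Psi(\mathbf f)$ changes by $o(1)$ when all entries are replaced by Gaussian ones. The entries are replaced one at a time: first those of layer 1, then those of layer 2, and so on.

*Step 1: Moments.* Write $\mathbf f=\mathbf f_0+x_e\mathbf f_1$, with $\mathbf f_0$ and $\mathbf f_1$ free of $x_e$. Take $H=4m$ and $b=cn$, with $c$ so small that $\theta\le1/4$. Apply Lemma 2.3 with $a=2$, with $R$ the square of the $j$th coordinate of $\mathbf f_1$, and with $Q=(f_j^+)^2$. Since $k\asymp n$, this gives $E|\mathbf f_1|^4=O(n^{-4})$.

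By Taylor's formula, replacing $x_e$ changes $E\Psi(\mathbf f)$ by $O(n^{-4})$ plus the difference of two terms of the form
$$T_e=\tfrac16E\,D^3\Psi(\mathbf f_0)[x_e\mathbf f_1,x_e\mathbf f_1,x_e\mathbf f_1].$$
Always $T_e=O(n^{-3})$. So layer 1 contributes $O(n^{-1})$ in total.

*Step 2: Cancellation.* Let $e$ lie in a later layer, and let $v$ be its tail. The edges entering $v$ already carry Gaussian entries. Write $\mathbf f_0=\mathbf f'+\mathbf f''$, where $\mathbf f'$ collects the monomials avoiding $v$. A fraction $j/n$ of the monomials of $f_j$ pass through $v$, so $E|\mathbf f''|^2=O(1/n)$ by (2.1).

Change the signs of all entries on the edges entering $v$. This preserves the joint law of the entries, fixes $\mathbf f'$ and $x_e$, and sends $\mathbf f_1$ to $-\mathbf f_1$. Thus $T_e$ vanishes if $\mathbf f_0$ is replaced by $\mathbf f'$. By Hölder's inequality,
$$|T_e|\le C\,E\big[\min(1,|\mathbf f''|)\,|\mathbf f_1|^3\big]\le C\big(E|\mathbf f''|^2\big)^{1/4}\big(E|\mathbf f_1|^4\big)^{3/4}=O(n^{-13/4}).$$
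The sum of the errors over all $kn^2$ edges is therefore $O(n^{-1/4})$.

*Step 3: The zeros.* By (2.1), $\sum_jE|f_j|r^j$ is bounded in $n$ for every $r$. So in both models $f$ is tight as a random entire function. By Steps 1 and 2, the two models have the same limit along any subsequence on which both converge.

The spectral radius is the reciprocal of the smallest modulus of a zero of $f$, taken to be $0$ if there is no zero. By Hurwitz's theorem, this is a continuous function of $f$ on the entire functions with $f(0)=1$. Thus $\rho_n$ has the same limit as in the Gaussian model. ∎

### 2.4 The Proof of Theorem 1(c)

Here we use the original entries $\xi$. Put $\mathbf P_j=n^{-j/2}\mathbf X_j\cdots\mathbf X_1$. Since the factors are i.i.d., we may take $\mathbf P=\mathbf P_k$. Let $v_0$ be uniform on the unit sphere of $\mathbb C^n$ and independent of the matrices. Put
$$V_j=|\mathbf P_jv_0|^2,\qquad c_n=\psi(n)-\log n-\chi n^{-2}.$$

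**Lemma 2.9.** *If $k/n\to\infty$ and $k=o(n^4)$, then $(\log V_k-kc_n)/\sqrt{k/n}$ converges weakly to $N(0,1)$. Also, $\log(V_{k-1}/V_{k-n})$ is tight.*

**Proof.** Fix a unit vector $v$ and put $q=q(v)=\sum_i|v_i|^4$. The coordinates $\eta_i$ of $\mathbf X_1v$ are i.i.d., and $E|\eta_i|^8\le C$ by Rosenthal's inequality. Expanding in cumulants gives $E|\eta_i|^4=2+\chi q$ and $E|\eta_i|^6=6+O(q)$. So $W=n^{-1}\sum_i(|\eta_i|^2-1)$ satisfies $EW=0$ and
$$EW^2=\frac{1+\chi q}n,\qquad EW^3=\frac{2+O(q)}{n^2},\qquad EW^4=\frac{3+O(q)}{n^2}+O(n^{-3}).$$

Split $W=W'+W''$ by truncating the summands at $n^{1/4}$ and recentering. Rosenthal's inequality gives $E|W'|^5=O(n^{-5/2})$ and $E|W''|^4=O(n^{-3})$. Hence
$$E[W^4\min(1,|W|)]=O(n^{-5/2}).$$
The $|\eta_i|^2$ are nonnegative with bounded variance, so Chernoff's bound also gives $\mathbb P(W<-1/2)\le\exp(-cn)$.

Let $\phi(w)=\log\max(1+w,1/2)$. For $w\ge-1$, it differs from $w-w^2/2+w^3/3-w^4/4$ by at most $Cw^4\min(1,|w|)$. Since $\psi(n)-\log n=-1/(2n)-1/(12n^2)+O(n^{-4})$, we get
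$$E\phi(W)=\psi(n)-\log n-\frac{\chi q}{2n}+O\big(qn^{-2}+n^{-5/2}\big), \tag{2.12}$$
$$\operatorname{Var}\phi(W)=\frac1n+O\big(qn^{-1}+n^{-3/2}\big),\qquad E\phi(W)^4=O(n^{-2}). \tag{2.13}$$

Let $v'=\mathbf X_1v/|\mathbf X_1v|$, or a fixed unit vector if $\mathbf X_1v=0$. In the first case $nq(v')=(1+W)^{-2}n^{-1}\sum_i|\eta_i|^4$. Separating the event $W<-1/2$ and using the eighth moment, we find
$$E|nq(v')-2|\le C\big(q(v)+n^{-1/2}\big). \tag{2.14}$$

Now iterate $v\mapsto v'$, starting from $v_0$ and using $\mathbf X_j$ at step $j$. This produces vectors $v_j$ and variables $W_j$, and w.h.p. $\log V_j=\sum_{i\le j}\phi(W_i)$ for all $j\le k$. We have $Eq(v_0)\le2/n$. By (2.14), $Eq(v_j)\le C/n$ for all $j$, and $E|nq(v_j)-2|\le Cn^{-1/2}$ for $j\ge1$.

By (2.12), the conditional means of the $\phi(W_j)$ sum to
$$kc_n+O_P(kn^{-5/2}+n^{-2})=kc_n+o_P(\sqrt{k/n}).$$
By (2.13), the conditional variances sum to $(1+o_P(1))k/n$, and Lyapunov's ratio is $O(1/k)$. The martingale central limit theorem (Hall and Heyde, 1980, Corollary 3.1) gives the first assertion. The second holds because every conditional mean and variance is $O(1/n)$. ∎

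**Proof of Theorem 1(c).** Put $U_j=\|\mathbf P_j\|_{HS}/\sqrt n$ and $U=U_{k-n}$. These are positive w.h.p. for $j\le k$.

*Step 1: $\log(V_j/U_j^2)$ is tight.* Given $\mathbf P_j$, the ratio has the law of $(n/|Z|^2)\sum_iw_i|Z_i|^2$. Here $Z$ is a standard complex Gaussian vector, and the weights $w_i\ge0$ sum to one. The sum has mean one. It is at most $\varepsilon$ with probability at most $3\prod_i(1+w_i/\varepsilon)^{-1}\le3\varepsilon$. This proves the claim. By Lemma 2.9, $\log(U_{k-1}/U)$ is also tight.

*Step 2: Upper bounds on the coefficients.* Condition on $\mathbf P_{k-n}$, and use the orthogonality leading to (2.1) for the remaining $n$ factors. This gives
$$E\big[|f_m|^2\mid\mathbf P_{k-n}\big]=\frac{m!}{n^m}\prod_{i<m}\Big(1-\frac in\Big)^{n-1}\operatorname{tr}\wedge^m(\mathbf P_{k-n}\mathbf P_{k-n}^*)\le U^{2m}\exp\Big\{-\frac{m(m-1)}4\Big\}.$$
So, outside an event of probability at most $C/A^2+o(1)$,
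$$|f_m|U^{-m}\le A\exp(-m^2/16)\qquad\text{for all }m\ge1. \tag{2.15}$$

*Step 3: A lower bound on $f_1$.* Given $\mathbf P_{k-2}$, the rows of $\mathbf P_{k-1}$ are i.i.d. Their squared norms have mean $U_{k-2}^2$ and second moment at most $CU_{k-2}^4$. Hence the largest entry of $\mathbf P_{k-1}$ is $o_P(\|\mathbf P_{k-1}\|_{HS})$.

By Lyapunov's central limit theorem, applied conditionally on $\mathbf P_{k-1}$,
$$\frac{f_1}{U_{k-1}}=-\frac{\operatorname{tr}(\mathbf X_k\mathbf P_{k-1})}{\|\mathbf P_{k-1}\|_{HS}}$$
converges weakly to a standard complex Gaussian. With Step 1, it follows that $\limsup_n\mathbb P(|f_1|/U<1/A)\to0$ as $A\to\infty$.

*Step 4: Conclusion.* Consider the entire functions $1+\sum_{m\ge1}a_mz^m$ with $|a_m|\le A\exp(-m^2/16)$ and $|a_1|\ge1/A$. They form a compact set. Each is nonconstant and of order zero, so it has a zero by Hadamard's theorem. By Hurwitz's theorem, the smallest modulus of a zero lies between two positive constants depending only on $A$.

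Applying this to $f(z/U)$, with (2.15) and Step 3, shows that $\log(\rho_n/U)$ is tight. By Step 1,
$$2\log\rho_n=\log V_{k-n}+O_P(1).$$
Since $nc_n=O(1)$, the result follows from Lemma 2.9 with $k-n$ in place of $k$. ∎

### 2.5 The Proof of Theorem 2

Suppose $k=o(n^3)$. Every subsequence has a further subsequence on which $k/n$ converges in $[0,\infty]$, and Theorem 1 applies along it. The only term depending on the law of $\xi$ is the shift in (c), which equals $\chi\sqrt{k/n^3}$ and tends to $0$. So $\rho_n$ and $\rho_n^G$ have the same continuous limit law under the same normalization. Hence $D_n\to0$.

Suppose $k/n^3\to s$. Under the Gaussian normalization in (c), the limits for $\rho_n$ and $\rho_n^G$ are $N(-\chi\sqrt s,1)$ and $N(0,1)$. The Kolmogorov distance between these laws is $2\Phi(|\chi|\sqrt s/2)-1$. ∎
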